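\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Exponentially many minimal spheres]{Exponentially many minimal spheres and limit laminations with two-dimensional singular sets}
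\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed $3$-manifold has an open set of metrics for which the number of embedded minimal $2$-spheres grows at least exponentially with the area. For the same metrics, there is a sequence of embedded minimal spheres whose curvature blows up at every point of a strictly stable sphere outside a small disk. If the manifold admits positive scalar curvature, then the metrics can be taken to have it. For generic such metrics, the expected picture had two singular points on the stable sphere.

Both results come from a dynamical system. Every strictly stable sphere carries a canonical smooth self-map, defined by the Green's function of its Jacobi operator. Chains of catenoidal necks can be made to follow backward orbits of this map, and the map can be chaotic.
\end{abstract}

\maketitle

\section{Introduction}

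When the solutions of a geometric variational problem do not form a compact family, two questions come first. How quickly does their number grow with the energy, and on what set can a sequence of them concentrate? For embedded minimal surfaces of fixed genus in a $3$-manifold, there have been good reasons to expect tame answers, at least for generic metrics of positive scalar curvature. We will see that neither answer is tame, already for spheres and on an open set of metrics. The expected picture, and the earlier examples, are recalled after the statements.

Let $(M,g)$ be a closed Riemannian $3$-manifold, and let $\cN(g,a)$ be the number of embedded minimal $2$-spheres of area at most $a$. The \emph{singular set} $\cS$ of a sequence of embedded minimal surfaces $\Sigma_i$ consists of the points $x$ where
\begin{equation}
 \sup_{B_r(x)\cap\Sigma_i}|A|\to\infty \quad\text{for every } r>0\, .
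\end{equation}
Here $A$ is the second fundamental form. The sequence \emph{converges to a singular lamination} if $\cS\ne\emptyset$ and, on $M\setminus\cS$, the curvatures are locally bounded and the surfaces converge to a minimal lamination. By a \emph{round cylinder} in $M$ we mean an open set isometric to the product of a round $2$-sphere and an interval.

\begin{Thm}\label{t:main}
Suppose that $(M,g_0)$ contains a round cylinder, and let $\kappa,\rho>0$. Every $C^2$ neighborhood of $g_0$ contains a non-empty $C^\infty$-open set $\cU$ of metrics so that each $g\in\cU$ has a strictly stable minimal sphere $S$ and the following hold.
\begin{enumerate}
\item[(1)] $\cN(g,a)\geq \e^{\kappa a}$ for all large $a$.
\item[(2)] There is a sequence of embedded minimal spheres converging to a singular lamination whose singular set $\cS\subset S$ contains all of $S$ outside a disk of radius $\rho$.
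\item[(3)] Uncountably many distinct singular laminations are limits of embedded minimal spheres. Their singular sets include a Cantor set and, for every $m\geq1$, a set of exactly $2m$ points.
\end{enumerate}
In (2) and (3), the lamination is the union of $S\setminus\cS$ and one complete embedded minimal plane.
\end{Thm}

Metrics with a round cylinder are $C^0$-dense.\footnote{Make the metric flat on a tiny ball. Then replace the warping function $r$ in $dr^2+r^2g_{\Sp^2}$ by a uniformly close one that is constant on a short interval.} If $M$ admits positive scalar curvature, then the connected sum construction of Gromov and Lawson, \cite{GL}, gives such a metric with a round cylinder; see also section 4 of \cite{CD}. On $\Sp^3$ we can use a capped cylinder of non-negative sectional curvature. This gives:

\begin{Cor}
On every closed $3$-manifold, (1)--(3) hold for a $C^\infty$-open and $C^0$-dense set of metrics. If the manifold admits positive scalar curvature, then they hold for a non-empty open set of metrics of positive scalar curvature. On $\Sp^3$, these metrics can have scalar curvature at least one and sectional curvature at least $-\epsilon$, for any $\epsilon>0$.
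\end{Cor}

Since the sets are open, they contain bumpy metrics by White's theorem, \cite{W1}, and no other notion of a generic metric can avoid them. The Morse index of a minimal sphere is at most linear in its area, \cite{EM}, so the count by index is also at least exponential.

The main new ingredient is a fact about Schr\"odinger operators on the sphere.

\begin{Thm}\label{t:green}
Let $S$ be a Riemannian $2$-sphere, let $L=\Delta+q$ with $q$ smooth and $-L$ positive definite, and let $G$ be the Green's function. For each $x\in S$, there is exactly one point $f(x)\neq x$ so that $x$ is a critical point of $G(\cdot,f(x))$. The map $f:S\to S$ is smooth, and this critical point is non-degenerate if and only if $df(x)$ is invertible.
\end{Thm}

We call $f$ the \emph{Green map}. Applied to the Jacobi operator, where $q=|A|^2+\Ric(\nn,\nn)$, the theorem attaches a dynamical system to each strictly stable minimal sphere. We will show that, after one small change of the metric, every sufficiently robust backward orbit of $f$ from a given point is followed by the necks of a sequence of embedded minimal spheres. The singular set of the sequence is the set of accumulation points of the orbit; see Theorem \ref{t:glue}.

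\subsection{Singular limit laminations}

In positive Ricci curvature, the embedded minimal surfaces of a fixed genus form a compact space by Choi and Schoen, \cite{CS}. Metrics with no Morse index bound in a fixed genus were found by Colding and Hingston, \cite{CH}, by Hass, Norbury and Rubinstein, \cite{HNR}, and, in positive scalar curvature, by Colding and De Lellis, \cite{CD}. The limit laminations in \cite{CD} have two singular points on a strictly stable sphere.

Colding, De Lellis and Minicozzi, \cite{CDM}, proposed that for bumpy metrics of positive scalar curvature an end of a limit leaf always approaches a stable sphere in one of two ways: by catenoidal necks accumulating over two points, or by a pair of double spiral staircases. Their three circles theorem was aimed at the moduli space of such leaves. Parts (2) and (3) of Theorem \ref{t:main} show that this description of the ends fails, and that the set of limit leaves can be uncountable throughout an open set of metrics.

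Part (2) also contrasts with the known structure theorems. For fixed genus surfaces in expanding balls of $\RR^3$, see Colding and Minicozzi, \cite{CM}. For embedded disks in an open subset of $\RR^3$, the singular set lies in a $C^1$ curve, \cite{W2}. Hoffman and White, \cite{HW}, and Kleene, \cite{Kl}, realized any closed subset of a segment, using disks with boundary.

The closest earlier work is that of Qiu and Yin, \cite{QY}. They found an open set of metrics of positive scalar curvature on $\mathbf{RP}^3$ whose lifts to $\Sp^3$ have embedded minimal spheres of unbounded index.\footnote{Kramer, \cite{Kr}, had found an open set of metrics with stable embedded spheres of unbounded area. These cannot have positive scalar curvature.} Their spheres are chains of sheets near an almost round stable sphere. The neck sizes satisfy $\tau_k\log(2/\tau_k)\approx\tau_{k-1}$, and each neck is placed at the nearly antipodal minimum of the Green's function with pole at the previous neck. We use the same kind of chain. What is new here is the Green map, the freedom to follow its different inverse branches, and the resulting exponential growth and large singular sets. The use of Green's functions to balance necks goes back to Traizet, \cite{T}, and to the linearized doubling method; see Kapouleas and McGrath, \cite{KM}. We will prove the gluing theorem that we need in full.

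We do not prove an upper bound for $\cN(g,a)$, nor that every degeneration by necks comes from the Green map. We also leave open whether the singular set can be the entire stable sphere.

\subsection{Outline of the paper}

In Section \ref{s:green}, we prove Theorem \ref{t:green} and define robust orbits. In Section \ref{s:chaos}, we find a potential on the round sphere whose Green map has exponentially many robust backward orbits, and one that is dense outside a small disk.

Section \ref{s:glue} contains the gluing theorem. The idea is as follows. The $k$-th sheet is pulled up by a neck of size $\tau_k$ at a point $p_k$ and down by a neck of size $\tau_{k+1}$ at $p_{k+1}$. It is therefore close to the graph of
\begin{equation}
 \tau_k\,G(\cdot,p_k)-\tau_{k+1}\,G(\cdot,p_{k+1})\, .
\end{equation}
A catenoid fits between sheets $k-1$ and $k$ when their separation is right and their slopes agree. To leading order, this means that
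\begin{equation}
 2\tau_k\log\frac{2}{\tau_k}=\tau_{k-1}\,G(p_k,p_{k-1})\quad\text{and}\quad d_xG(p_k,p_{k-1})=0\, .
\end{equation}
The second equation says that $f(p_k)=p_{k-1}$. The error in it is of order $1/|\log\tau_k|$, which is much smaller than $1/k$.

Theorem \ref{t:main} is proven in Section \ref{s:proof}. Appendix \ref{s:app} has the linear estimate on the catenoid.

\section{The Green map of a strictly stable sphere}\label{s:green}

Throughout this section, $S$ and $L$ are as in Theorem \ref{t:green}. We normalize $G$ by $L\,G(\cdot,p)=-2\pi\delta_p$. It is positive and symmetric. Off the diagonal it is smooth and depends continuously, with all derivatives, on the metric and the potential.

An isothermal coordinate $y$ is \emph{centered at $p$} if $y(p)=0$ and the metric is $\e^{2\sigma}|dy|^2$ with $\sigma(0)=0$. We write $r=|y|$. Since $\Delta_y(G+\log r)=-\e^{2\sigma}q\,G$, the $W^{2,p}$ and Schauder estimates (see \cite{GT}) show that
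\begin{equation}\label{e:Gexp}
 G(\cdot,p)+\log r-\tfrac14\,q(p)\,r^2\log r \quad\text{is bounded in } C^{2,1/2}\, .
\end{equation}

\subsection{Existence of the Green map}

The proof of Theorem \ref{t:green} is a nodal domain argument, in the spirit of Kneser's proof of the Rad\'o--Kneser theorem and of Cheng, \cite{Ch}.

\begin{proof}
(of Theorem \ref{t:green}.) Fix $x$ and a coordinate $y$ centered there. Let $Y=(w_1,w_2)$ be the components of $d_xG(x,p)$, as functions of $p\neq x$. They satisfy $Lw_i=0$, and near $x$
\begin{equation}\label{e:dipole}
 w_i=\frac{y_i}{r^2}+O(1)\, ,\qquad dw_i=d\Big(\frac{y_i}{r^2}\Big)+O(r^{-1})\, .
\end{equation}
This holds because the Laplacian of $w_i-y_i/r^2$ is $O(1/r)$, and so is in $L^p$ for $p<2$.

Let $w$ be a non-trivial linear combination of $w_1$ and $w_2$. By \eqref{e:dipole}, each of $\{w>0\}$ and $\{w<0\}$ meets a small punctured disk about $x$ in a connected set. Every nodal domain has $x$ in its closure, since otherwise the restriction of $w$ to it would contradict the positivity of $-L$. Hence $\{w>0\}$ and $\{w<0\}$ are connected.

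It follows that $w$ and $dw$ have no common zero. Indeed, near such a point $p$ there would be at least four sectors where $w$ has alternating signs, \cite{Ch}. We could join two positive sectors to get a simple closed curve in $\{w>0\}\cup\{p\}$. Since $S$ is a sphere, this curve would disconnect $\{w<0\}$.

This has two consequences. First, $dY$ is invertible at each zero of $Y$, so there are finitely many zeros. Second, the $1$-form $w_1\,dw_2-w_2\,dw_1$ is non-zero at each $p$ with $Y(p)\ne0$; to see this, take $w=w_1(p)\,w_2-w_2(p)\,w_1$. This form has index one at each zero of $Y$ and, by \eqref{e:dipole}, also at $x$. The indices add up to two, so $Y$ has exactly one zero $f(x)$.

Since $d_pd_xG$ is invertible at $(x,f(x))$, the implicit function theorem shows that $f$ is smooth. The last claim follows from differentiating $d_xG(x,f(x))=0$.
\end{proof}

The implicit function theorem also shows that $f$ depends continuously, in $C^\infty$, on the metric and the potential.

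\begin{Exa}
If $S$ is round and $q$ is a negative constant, then $f$ is the antipodal map by symmetry. Each orbit consists of two points, in agreement with the two singular points in \cite{CD}.
\end{Exa}

\subsection{Robust backward orbits}

Identify $S$ with the unit sphere in $\RR^3$ by a diffeomorphism, so that each $e\in\RR^3$ gives a function $\langle e,\cdot\rangle$ on $S$. Fix $\delta>0$ so that $10\delta$ is less than both the injectivity radius and $\min_x\dist(x,f(x))$.

A \emph{backward orbit} is a sequence $x_0,x_1,\dots$ with $f(x_k)=x_{k-1}$. Its \emph{limit set} is the set of limits of its convergent subsequences.

\begin{Def}\label{d:robust}
A backward orbit is \emph{$\eta$-robust} if there are continuous maps $P_k=P_k(e_1,\dots,e_k)\in S$, defined for all $e_j\in\RR^3$ with $|e_j|\leq\eta/j$, so that $P_0=x_0$ and:
\begin{itemize}
\item $P_k$ is a critical point of $G(\cdot,P_{k-1})-\langle e_k,\cdot\rangle$.
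\item The numbers $\sup_e\dist(P_k,x_k)$ are at most $\delta$ and tend to zero as $k\to\infty$.
\end{itemize}
\end{Def}

\section{Weakly stable round spheres: A chaotic Green map}\label{s:chaos}

In this section, we consider operators $L_\mu=\Delta-\mu V$ on the round unit sphere $\Sp^2$, where $\mu>0$ is small. The main result is the following.

\begin{Pro}\label{p:orbits}
Given an integer $J\geq2$ and an open disk $D\subset\Sp^2$, there are $V\in C^\infty(\Sp^2)$ and $\delta>0$ with the following property. For each small $\mu>0$, the operator $-L_\mu$ is positive definite, and there is $\eta>0$ so that for every metric and potential $C^\infty$-close to the round metric and $-\mu V$:
\begin{enumerate}
\item[(1)] There is an $\eta$-robust backward orbit for each infinite word in the letters $1,\dots,J$. If two words differ in the $i$-th letter, then their points $x_{2i}$ are more than $10\delta$ apart. The limit sets include a Cantor set and a set of $2m$ points for every $m\geq1$.
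\item[(2)] There is an $\eta$-robust backward orbit whose limit set contains $\Sp^2\setminus D$.
\end{enumerate}
All of these orbits start at one point $b$, which depends continuously on the metric and the potential.
\end{Pro}

\subsection{The limit as $\mu$ goes to zero}

Given $\Psi\in C^\infty(\Sp^2)$, set
\begin{equation}
 V=\tfrac12+\Delta\Psi\quad\text{and}\quad\Gamma(x,p)=\Psi(x)-\log|x-p|_{\RR^3}\, .
\end{equation}

\begin{Lem}\label{l:limit}
For small $\mu>0$, the operator $-L_\mu$ is positive definite. On compact sets off the diagonal, $G_\mu-1/\mu$ is bounded in every $C^k$, and $d_xG_\mu\to d_x\Gamma$ smoothly as $\mu\to0$.
\end{Lem}

\begin{proof}
The mean of $V$ is $1/2$, so the lowest eigenvalue of $-L_\mu$ is $\mu/2+O(\mu^2)$. Since $\Delta_x\Gamma=V-2\pi\delta_p$, the function $R=G_\mu(\cdot,p)-1/\mu-\Gamma(\cdot,p)$ satisfies $L_\mu R=\mu V\Gamma$. This gives first $\|R\|_{L^2}\leq C$ and then $\|\Delta R\|_{L^2}\leq C\mu$. Thus $R$ is bounded and its oscillation is $O(\mu)$, uniformly in $p$. Off the diagonal, $u=G_\mu-1/\mu$ satisfies
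\begin{equation}
 (\Delta_x+\Delta_p)\,u=(V(x)+V(p))\,(1+\mu u)\, ,
\end{equation}
so the lemma follows from interior estimates.
\end{proof}

Choose any conformal identification of $\Sp^2$ with $\CC\cup\{\infty\}$. The logarithms of the chordal distance and of the distance in $\CC$ differ by a smooth function of $x$ plus a smooth function of $p$. Hence the equation $d_x\Gamma=0$ reads
\begin{equation}\label{e:model}
 d\Psi_0(x)=\operatorname{Re}\frac{dx}{x-p}\, ,
\end{equation}
where $\Psi_0-\Psi$ is a fixed smooth function on $\CC$. This has a unique solution $p=f_\Psi(x)$ in $\Sp^2\setminus\{x\}$, and the solution is non-degenerate. By Lemma \ref{l:limit} and the implicit function theorem, the Green map of $L_\mu$ converges smoothly to $f_\Psi$.

It follows from \eqref{e:model} that we can prescribe $f_\Psi$ near a compact subset of $\CC$ to be any map $f$ without fixed points for which $\operatorname{Re}\,[dx/(x-f(x))]$ is exact.

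\subsection{A skew product on an annulus}

Fix an integer $\ell\geq1000J$ with $\ell\equiv1\pmod 4$. Fix also a smooth function $\varphi$ on $\RR$ with
\begin{equation}
 0<\varphi'\leq2\, ,\quad|\varphi|\leq\tfrac12\, ,\quad\text{and}\quad\varphi(t)=2t\ \text{ for }|t|\leq\tfrac15\, .
\end{equation}
On the annulus $\cA=\Sp^1\times[-2,2]$, define
\begin{equation}
 \Theta_0(\theta,t)=\big(\ell\theta,\ \varphi(t)+\cos\ell\theta\big)\, .
\end{equation}
This is a variant of Viana's skew products, \cite{V}, and the proof of (3) below uses the mechanism of the blenders of Bonatti and D\'iaz, \cite{BD}. We measure lengths in $\cA$ with the norm $\max\{4|d\theta|,|dt|\}$. Let $\cB$ be the closed ball of radius $1/10$ about $(\pi/2,0)$.

\begin{Lem}\label{l:skew}
Every map $\Theta$ that is $C^1$-close to $\Theta_0$ has the following properties.
\begin{enumerate}
\item[(1)] It is a local diffeomorphism of $\cA$ into its interior, and $\|(d\Theta)^{-1}\|\leq2/3$ where $|t|\leq1/5$.
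\item[(2)] It has inverse branches $T_1,\dots,T_J$ mapping $\cB$ into its interior, with Lipschitz constant $2/3$. Their images are a definite distance apart.
\item[(3)] If $b$ is the fixed point of $T_1$, then $\bigcup_n\Theta^{-n}(b)$ is dense in $\cA$.
\end{enumerate}
\end{Lem}

\begin{proof}
The map $\Theta_0$ is a local diffeomorphism into $\{|t|\leq3/2\}$. Where $|t|\leq1/5$, the inverse of its differential is $(u,v)\mapsto(u/\ell,\,(v+u\sin\ell\theta)/2)$, which has norm at most $5/8$. On $\cB$ it has the inverse branches
\begin{equation}
 T_j(\theta,t)=\Big(\frac\pi2+\frac{\theta-\pi/2+2\pi(j-1)}{\ell},\ \frac{t-\cos\theta}2\Big)\, ,\qquad 1\leq j\leq\ell\, .
\end{equation}
Their images are disjoint, and they lie in the interior of $\cB$ for $j\leq J$. All of this persists for $\Theta$, with $2/3$ in place of $5/8$. This gives (1) and (2).

Let $Q=\{|t|\leq1/20\}$. The point $T_j(b)$ is close to $(\pi/2+2\pi(j-1)/\ell,\,0)$ for each $j\leq\ell$. Therefore,
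\begin{equation}\label{e:hit}
 \text{every open ball of radius $1/10$ centered in $Q$ meets }\Theta^{-1}(b)\, .
\end{equation}

Call a curve \emph{flat} if $|dt/d\theta|\leq2$ along it, and call the variation of $\theta$ its \emph{width}. The image of a flat curve under $\Theta_0$ has slope at most $1+4/\ell$. Hence $\Theta$ takes flat curves to flat curves and multiplies the width by at least $\ell/2$. On a flat curve of width at least $1/20$, the function $\cos\ell\theta$ takes both values $\pm1$, so the image crosses $Q$ from one side to the other. This crossing is again flat with width at least $1/20$.

Let $U$ be a non-empty open subset of the interior of $\cA$, and choose a flat curve in $U$. Some iterate of it has width at least $1/20$. Repeating the last step gives a nested sequence of compact subarcs, and thus a point $z\in U$ with $\Theta^n(z)\in Q$ for all large $n$.

Finally, if $w\in Q$ and $R\leq1/10$, then lifting segments and using (1) shows that $\Theta(B_R(w))$ contains $B_{3R/2}(\Theta(w))$. Since $\Theta$ is open, $\Theta^n(U)$ contains $B_{1/10}(\Theta^n(z))$ for large $n$. Now (3) follows from \eqref{e:hit}.
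\end{proof}

We next realize such a map as the second iterate of some $f_\Psi$. For small $\beta>0$, embed $\cA$ in $\CC$ by $x=(1+\beta t)\,\e^{i\theta}$, and let $\cA'=\{1/2\leq|x/4|^\ell\leq2\}$. Set
\begin{align}
 f(x)&=4\,(1+\beta\varphi(t))^{1/\ell}\,\e^{i\theta}&&\text{near }\cA\, ,\\
 f(x)&=(x/4)^\ell+\beta&&\text{near }\cA'\, .
\end{align}
This is a local diffeomorphism without fixed points, and it takes $\cA$ into the interior of $\cA'$. Near $\cA$, the form $\operatorname{Re}\,[dx/(x-f(x))]$ equals $d|x|/(|x|-|f(x)|)$, which is exact because $|f|$ is radial. Near $\cA'$, it is the real part of a holomorphic form. Its period vanishes since it is invariant under complex conjugation, which reverses the orientation of the core circle. We conclude that $f=f_\Psi$ near $\cA\cup\cA'$ for some $\Psi$.

On $\cA$ we have
\begin{equation}
 f^2(x)=\e^{i\ell\theta}\,\big(1+\beta\varphi(t)+\beta\,\e^{-i\ell\theta}\big)\, .
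\end{equation}
In the coordinates $(\theta,t)$, this is $\Theta_0+O(\beta)$ in $C^1$. Fix $\beta$ so small that Lemma \ref{l:skew} applies to $f^2$ and to all nearby maps.

\subsection{The proof of Proposition \ref{p:orbits}}

\begin{proof}
(of Proposition \ref{p:orbits}.) Choose the conformal identification of $\Sp^2$ with $\CC\cup\{\infty\}$ so that $\cB$ contains $\Sp^2\setminus D$. Take $\Psi$ as above. Choose $\delta$ as in Section \ref{s:green} for the map $f_\Psi$, and also so that the sets $T_j(\cB)$ are more than $10\delta$ apart.

Fix a small $\mu$, and let $f$ now be the Green map of a metric and potential close to those of $L_\mu$. Then $\Theta=f^2$ satisfies Lemma \ref{l:skew}, the conditions on $\delta$ still hold, and $b$ varies continuously.

By Theorem \ref{t:green}, each $x\in\cA\cup f(\cA)$ is a non-degenerate critical point of $G(\cdot,f(x))$. For $p$ near $f(x)$ and $e$ small, $G(\cdot,p)-\langle e,\cdot\rangle$ therefore has a unique critical point near $x$. It is a $C^1$ function of $(p,e)$, and for $e=0$ it is given by the local inverse of $f$. The sizes of the neighborhoods and the $C^1$ bounds are uniform in $x$, the metric, and the potential.

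Along a backward orbit with all $x_{2i}\in\cA$, this defines the maps $P_k$ inductively, for as long as they stay close enough to the $x_k$. Let $d_i$ be the supremum over $e$ of the distance from $P_{2i}$ to $x_{2i}$, in the norm on $\cA$. There is a uniform constant $C_0$ so that
\begin{align}
 d_i&\leq C_0\,(d_{i-1}+\eta/i)\, ,\label{e:bad}\\
 d_i&\leq\tfrac23\,d_{i-1}+C_0\,\eta/i\quad\text{if }x_{2i}\in\cB\, .\label{e:good}
\end{align}
The second bound uses (1) in Lemma \ref{l:skew}. The right side of \eqref{e:bad} also bounds the distance from $P_{2i-1}$ to $x_{2i-1}$. Since $\sum_{j\leq i}(2/3)^{i-j}/j\leq9/i$, a run of steps in $\cB$ after time $i_0$ gives
\begin{equation}\label{e:run}
 d_i\leq(2/3)^{i-i_0}\,d_{i_0}+9\,C_0\,\eta/i\, .
\end{equation}
Fix $\eta$ so small that, whenever $d_{i-1}\leq(1+9C_0)\,\eta$, the maps $P_{2i-1}$ and $P_{2i}$ are defined and are within $\delta$ of the orbit.

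For (1), given a word $j_1j_2\dots$, set $x_0=b$, $x_{2i}=T_{j_i}(x_{2i-2})$, and $x_{2i-1}=f(x_{2i})$. This orbit is $\eta$-robust by \eqref{e:run}. The $T_j$ are injective contractions with disjoint images, so their attractor $K$ is a Cantor set, whose points correspond bijectively to infinite words. A word containing every finite word gives the limit set $K\cup f(K)$, which is a Cantor set. A periodic word of least period $m$ gives a periodic orbit of $f$ with $m$ points in $\cA$ and $m$ points in $\cA'$.

For (2), use Lemma \ref{l:skew} to choose a sequence $z_j$, dense in the interior of $\cB$, with $\Theta^{l_j}(z_j)=b$. Starting at $b$, we build the orbit in stages. In the $j$-th stage, we apply $T_1$ a large number $n_j$ of times, which brings us close to $b$. We then make an excursion of $l_j$ steps, following the local inverse of $\Theta^{l_j}$ that takes $b$ to $z_j$.

If $n_j$ is large, then the excursion ends in $\cB$ and within $1/j$ of $z_j$. Moreover, by \eqref{e:run} and $l_j$ applications of \eqref{e:bad}, we can make $d_i\leq\eta/j$ throughout the excursion. In the next run, \eqref{e:run} gives $d_i\leq\eta/j+9C_0\eta/i$. Hence the orbit is $\eta$-robust. Its limit set contains $\cB$.
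\end{proof}

\section{From backward orbits to minimal spheres: The gluing theorem}\label{s:glue}

Throughout this section, $S$ is any strictly stable embedded minimal sphere in $(M,\hat g)$. Let $L$ be its Jacobi operator, let $\delta$ be as in Section \ref{s:green}, and let $(x,z)$ be Fermi coordinates, where $z$ is the signed distance to $S$.

A chain of sheets needs a top sheet, which we hold up by a small conformal bump. Fix $\hat x\in S$ and a smooth function $\psi>0$ that equals $G(\cdot,\hat x)$ outside $B_\delta(\hat x)$. Fix $\varsigma\in C^\infty_0(0,\infty)$ that equals one on $[\frac12\min\psi,2\max\psi]$, and set
\begin{equation}\label{e:bump}
 w_\epsilon=\tfrac12\,\epsilon\,z\,\varsigma(z/\epsilon)\,L\psi(x)\quad\text{and}\quad g_\epsilon=\e^{2w_\epsilon}\,\hat g\, .
\end{equation}

If $g$ is close to $g_\epsilon$, then $g'=\e^{-2w_\epsilon}g$ is close to $\hat g$. So $g'$ has a strictly stable minimal sphere $S_g$ close to $S$, which we identify with $S$ as a normal graph. Near $S_g$ we have $g=g'$. When working with $g$, we let $(x,z)$ be the Fermi coordinates of $S_g$ for $g'$.

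\begin{Thm}\label{t:glue}
Given $\eta>0$, for each small $\epsilon>0$ there are a $C^\infty$ neighborhood $\cU$ of $g_\epsilon$ and a neighborhood $O$ of $\hat x$ so that the following holds. Let $g\in\cU$, and let $(x_k)$ be an $\eta$-robust backward orbit of the Green map of $S_g$ with $x_0\in O$. Then $(M,g)$ contains embedded minimal spheres $\Sigma_n$, $n\geq1$, and a complete embedded minimal plane $\Sigma_\infty$ so that:
\begin{enumerate}
\item[(1)] $\Area(\Sigma_n)\leq(n+2)\Area(S_g)$, and the index of $\Sigma_n$ is at least $n$.
\item[(2)] For $n\leq\infty$, the set where $\Sigma_n$ is tangent to $\partial_z$ consists of $n$ closed curves in disjoint ranges of heights. The $k$-th from the top lies over $B_{2\delta}(x_k)$.
\item[(3)] A subsequence of the $\Sigma_n$ converges to the singular lamination $\Sigma_\infty\cup(S_g\setminus\cS)$, and the singular set $\cS$ is the limit set of $(x_k)$.
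\end{enumerate}
\end{Thm}

\subsection{Conventions}

From now on, $S$, $L=\Delta+q$, and $G$ refer to $S_g$. We write $g=\e^{2w}g'$ and $g'=dz^2+\gamma_z$. After a small change in $\psi$, we may assume that $\psi=G(\cdot,x_0)$ outside $B_{2\delta}(x_0)$.

Our sign for the mean curvature is $H=-\operatorname{div}\nn$. Let $\cH(u)$ be the $g'$-mean curvature of the graph $z=u(x)$ for the upward normal, so that $\cH(u)$ is $Lu$ plus terms of at least second order in $u$. The graph is $g$-minimal when $\cH(u)=2\,\partial_\nn w$.

Constants $c,C>0$ depend only on $\hat g$, $\delta$, $\psi$ and $\varsigma$. In particular, they do not depend on $\epsilon$, on the orbit, or on the number of necks. We fix the H\"older exponent $\alpha=1/4$. By \eqref{e:bump}, we can take $\cU$ and $O$ so small, depending on $\epsilon$, that:
\begin{enumerate}
\item[(W1)] $w$ is supported in $B_{2\delta}(x_0)\times[c\epsilon,C\epsilon]$, and $|w|\leq C\epsilon^2$.
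\item[(W2)] If $\|u-\epsilon\psi\|_{C^{2,\alpha}(B_{3\delta}(x_0))}\leq c\epsilon$, then $2\,\partial_\nn w=\epsilon L\psi+O(\epsilon^2)$ in $C^{0,\alpha}(B_{3\delta}(x_0))$ along the graph of $u$.
\end{enumerate}

On each ball $B_{3\delta}(x_k)$, fix an isothermal chart with uniform bounds. Translating and dilating it gives a coordinate $y$ centered at any $p$ within $\delta$ of $x_k$, depending continuously on $p$. Fix $r_0<1/5$ so that $\{r\leq5r_0\}\subset B_\delta(p)$. Let $\zeta(r)$ be a cutoff function that is one for $r\leq r_0$ and zero for $r\geq2r_0$.

\subsection{The mean curvature of a neck}

For a function on the cylinder $\RR\times\Sp^1$ with coordinates $(s,\theta)$, let $|\cdot|_j(s)$ be the $C^{j,\alpha}$ norm on the part of its domain in $[s-1,s+1]\times\Sp^1$. Set
\begin{equation}
 \|\phi\|_j=\sup_s\ (\cosh s)^{-1/4}\,|\phi|_j(s)\, .
\end{equation}
Even and odd will refer to $\theta\mapsto\theta+\pi$. Let $\chi_+(s)$ be a cutoff function that is zero for $s\leq1$ and one for $s\geq2$, and let $\chi_-(s)=\chi_+(-s)$.

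Given a small $\tau>0$ and a height $h$, set $\Lambda=\log(2/\tau)$. In the coordinates $(y,z)$, consider the catenoid
\begin{equation}
 X(s,\theta)=(\tau\cosh s\ \e^{i\theta},\ h+\tau s)\, ,\qquad r=\tau\cosh s\leq5r_0\, .
\end{equation}
Its Euclidean normal is $\nu=(-\e^{i\theta}/\cosh s,\tanh s)$. Fix a rotationally equivariant field $Z(s,\theta)$, independent of $\tau$, with $\langle Z,\nu\rangle>0$ and with $Z=\pm\partial_z$ for $\pm s\geq1$. For $\pm s\geq1$, the surface $X+\Phi Z$ is the graph of $u=h+\tau s\pm\Phi$, where $(s,\theta)$ is regarded as a function of $y$.

The linearization in $\Phi$ of the Euclidean mean curvature is $r^{-2}\cJ\Phi$, where
\begin{equation}
 \cJ\Phi=\big(\partial_s^2+\partial_\theta^2+2\cosh^{-2}s\big)\big(\langle Z,\nu\rangle\,\Phi\big)\, .
\end{equation}
For $|s|\geq1$ we have $r\partial_r=\coth s\ \partial_s$ and $\langle Z,\nu\rangle=|\tanh s|$. Thus, as operators in $(s,\theta)$,
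\begin{equation}\label{e:Jend}
 \cJ=r^2\Delta_y+O(\cosh^{-2}s)\, .
\end{equation}

We will need two lemmas. The first is proven in Appendix \ref{s:app}.

\begin{Lem}\label{l:linear}
There is a linear map $N\mapsto(\phi,\xi)$, with $\xi\in\RR^2$, so that on $\RR\times\Sp^1$
\begin{equation}
 \cJ(\phi+\chi_+\,\xi\cdot y)=N\, ,\qquad\|\phi\|_2\leq C\|N\|_0\, ,\qquad\tau|\xi|\leq C\|N^{\rm odd}\|_0\, .
\end{equation}
The map $N\mapsto(\phi,\tau\xi)$ does not depend on $\tau$. On bounded sets, it is continuous for locally uniform convergence.
\end{Lem}

The second lemma shows that the largest error on a neck is even. This matters because only the odd part contributes to $\xi$, and so to the balancing of the neck.

\begin{Lem}\label{l:neck}
Suppose that $|h|\leq2\Lambda\tau$ and $|\Phi|_2\leq\Lambda^2\tau r$. The $g'$-mean curvature $H$ of $X+\Phi Z$, for the normal on the side of $Z$, satisfies
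\begin{equation}\label{e:neck}
 \big\|\,r^2\e^{2\sigma}H-\cJ\Phi-(\chi_+-\chi_-)\,r^2\e^{2\sigma}q\,u-E\,\big\|_0\leq C\tau^2\, ,
\end{equation}
where $E$ is even and $\|E\|_0\leq C\Lambda\tau^2$.
\end{Lem}

\begin{proof}
Let $g^h$ be the constant metric obtained by freezing the coefficients of $g'$ at $(0,h)$. Let $r^{-2}E$ be the mean curvature of $X$ in $g^h$. Since $y\mapsto-y$ is an isometry of $g^h$, the function $E$ is even. Since $g^h$ is within $C|h|$ of the Euclidean metric and the second fundamental form of $X$ is $O(\tau/r^2)$, we get $|E|_0\leq C|h|\tau$.

On $|s|\leq3$, dilate by $1/\tau$ about $(0,h)$. The metric becomes $g^h+O(\tau)$ in $C^2$, and the surface becomes a unit catenoid displaced by $\Phi/\tau=O(\Lambda^2\tau)$. Taylor expansion gives
\begin{equation}
 \tau H=\tau\,r^{-2}\,(E+\cJ\Phi)+O(\tau+\Lambda^4\tau^2)\, .
\end{equation}
Here $\e^{2\sigma}=1+O(\tau)$ and $r^2qu=O(\Lambda\tau^3)$, so \eqref{e:neck} holds in this region.

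On $\pm s\geq1$, we have $H=\pm\cH(u)$. The linearization of $\e^{2\sigma}\cH$ at zero is $\Delta_y+\e^{2\sigma}q$, so
\begin{equation}\label{e:graph}
 \e^{2\sigma}\cH(u)=a^{ij}(y,u,Du)\,u_{ij}+\e^{2\sigma}q\,u+O(u^2+|Du|^2)\, ,
\end{equation}
with $a^{ij}(y,0,0)=\delta^{ij}$. The operator $a^{ij}(0,h,Du)\,u_{ij}$ is the mean curvature in $g^h$. Set $\varpi=\Lambda^2\tau r$. In the norm $|\cdot|_0$,
\begin{equation}
 r\,Du,\ r^2D^2u=O(\tau+\varpi)\, ,\quad u-h=O(\tau|s|+\varpi)\, ,\quad ru,\ rh=O(\varpi)\, .
\end{equation}
Since $a^{ij}(y,0,0)$ is constant, we also have
\begin{equation}
 a^{ij}(y,u,Du)-a^{ij}(0,h,Du)=O(|u-h|+r|h|+r|Du|)\, .
\end{equation}
Each remainder is a sum of products of the displayed quantities with smooth functions of $(y,h,u,Du)$, so these bounds hold for the H\"older norms as well.

Multiply \eqref{e:graph} by $r^2$. Freezing the coefficients at $(0,h)$ and dropping the last term costs at most $C(\tau|s|+\varpi)(\tau+\varpi)$. Next, since $|h|+|D\Phi|\leq C\Lambda^2\tau$, expanding in $\Phi$ gives
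\begin{equation}
 \pm\,r^2a^{ij}(0,h,Du)\,u_{ij}=E+\cJ\Phi+O(\Lambda^2\tau\varpi)\, .
\end{equation}
The total error is at most $C\tau^2(|s|+\Lambda^4r)$. This is at most $C\tau^2(\cosh s)^{1/4}$, because $\cosh s=r/\tau$ and $\Lambda^4\tau^{1/4}$ is bounded.
\end{proof}

\subsection{Solving for all necks at once}

Fix $n\geq1$ and a constant $K\geq1$ to be chosen. The constants $C$ will not depend on $K$. We take $\epsilon$ small depending on $K$ and $\eta$, and $o(1)$ denotes a quantity that goes to zero with $\epsilon$, uniformly in $k$, $n$, and the orbit.

The surface will have sheets $0,\dots,n$, with the $k$-th neck joining sheet $k-1$ to sheet $k$. Terms that refer to a neck numbered $0$ or $n+1$ are zero. The unknowns are:
\begin{itemize}
\item numbers $\lambda_k$ in the interval $I=[\frac12\min G,\ 2\max_{\dist(x,p)\geq\delta}G]$, vectors $e_k\in\RR^3$ with $|e_k|\leq\eta/k$, and functions $\hat N_k$ on $\RR\times\Sp^1$ with $\|\hat N_k\|_0\leq K$, for $1\leq k\leq n$;
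\item functions $\hat F_k$ on $S$ with $\|\hat F_k\|_{C^{0,\alpha}}\leq1$, for $0\leq k\leq n$.
\end{itemize}
With locally uniform convergence, they form a compact convex subset of a Fr\'echet space. We will build sheets and necks from the unknowns, estimate their mean curvature, and then define a self-map of this set whose fixed points give minimal surfaces.

\medskip
\underline{Positions and sizes}. Set $p_k=P_k(e_1,\dots,e_k)$. Consecutive points are at least $8\delta$ apart. Set $G_k=G(\cdot,p_k)$ for $k\geq1$, and $G_0=\psi$. Starting with $\tau_0=\epsilon$, define the small numbers $\tau_k$ by
\begin{equation}\label{e:tau}
 2\,\Lambda_k\,\tau_k=\lambda_k\,\tau_{k-1}\, ,\qquad\text{where }\Lambda_k=\log(2/\tau_k)\, .
\end{equation}
Then $\Lambda_k-\Lambda_{k-1}=\log(2\Lambda_k/\lambda_k)$, which is uniformly large when $\epsilon$ is small. Hence
\begin{equation}\label{e:Lambda}
 k/\Lambda_k=o(1)\, .
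\end{equation}
We write $r_k$, $\sigma_k$, $\zeta_k$ for the functions associated to the coordinate centered at $p_k$. When only the $k$-th neck is involved, we drop its index.

\medskip
\underline{The sheets}. Set
\begin{equation}\label{e:sources}
 N_k=\tau_k^2\,\big(\Lambda_k\,\hat N_k^{\rm even}+\hat N_k^{\rm odd}\big)\quad\text{and}\quad F_k=\tau_k^{3/2}\,\hat F_k\, .
\end{equation}
Lemma \ref{l:linear}, applied to $N_k$, gives $\phi_k$ and $\xi_k$ with
\begin{equation}\label{e:phi}
 \|\phi_k\|_2\leq CK\Lambda_k\tau_k^2\quad\text{and}\quad|\xi_k|\leq CK\tau_k\, .
\end{equation}
Regard $\phi_k^\pm=\chi_\pm\phi_k$ and $N_k^\pm=\chi_\pm N_k$ as functions of $y$, using the half $\pm s>0$, and extend them by zero over $r\leq\tau_k$. Define functions on $S$ by
\begin{equation}
 B_k^\pm=q\,\zeta_k\,\phi_k^\pm+[\Delta,\zeta_k]\,\phi_k^\pm\, .
\end{equation}
The weight is $(r/\tau_k)^{1/4}$ and $\alpha=1/4$, so $\|B_k^\pm\|_{C^{0,\alpha}(S)}\leq CK\Lambda_k\tau_k^{7/4}\leq\tau_k^{3/2}$. Since $L$ is invertible, we can solve
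\begin{equation}\label{e:v}
 Lv_k=F_k+B_k^--B_{k+1}^+\, ,\qquad\text{with }\|v_k\|_{C^{2,\alpha}}\leq C\tau_k^{3/2}\, .
\end{equation}
Let $\vartheta_k=\tau_k\,(\log(2r_k/\tau_k)-|s|)$, which is positive and is $O(\tau_k^3/r_k^2)$. For $0\leq k\leq n$, set
\begin{align}
 U_k&=\tau_k\,G_k-\tau_{k+1}\,G_{k+1}+v_k\, ,\label{e:U}\\
 u_k&=U_k-\zeta_k\,(\phi_k^--\vartheta_k)+\zeta_{k+1}\,(\phi_{k+1}^+-\vartheta_{k+1})\, .\label{e:u}
\end{align}
For $k=0$, the first term in \eqref{e:U} is $\epsilon\psi$.

On the complement $\Omega_k$ of the disks $\{r_k<r_0/2\}$ and $\{r_{k+1}<r_0/2\}$, define $\cR_k$ by
\begin{equation}\label{e:R}
 \cH(u_k)=F_k-\frac{\zeta_k\,N_k^-}{r_k^2\,\e^{2\sigma_k}}+\frac{\zeta_{k+1}\,N_{k+1}^+}{r_{k+1}^2\,\e^{2\sigma_{k+1}}}+\cR_k\, ,
\end{equation}
except that for $k=0$ the left side is $\cH(u_0)-2\,\partial_\nn w$. On $\Omega_k$ we have $u_k=O(\tau_k)$ in $C^{2,\alpha}$, so $\cH(u_k)=Lu_k+O(\tau_k^2)$. Moreover, for each of the two necks, $L(\zeta\phi^\pm)=\zeta\Delta\phi^\pm+B^\pm$, and \eqref{e:Jend} gives $r^2\Delta_y\phi^\pm=N^\pm+O(K\tau^3)$ there. Combining this with \eqref{e:v}, and with (W2) when $k=0$, we get
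\begin{equation}\label{e:Rbound}
 \|\cR_k\|_{C^{0,\alpha}(\Omega_k)}\leq C\tau_k^2\, .
\end{equation}

\medskip
\underline{The necks}. Near $p_k$, let $W^+=U_{k-1}-\tau\log r$ and $W^-=U_k+\tau\log r$. Note that $\tau_{k-1}^{3/2}=o(\tau)$. By \eqref{e:Gexp} and \eqref{e:v}, the values and gradients at $y=0$ satisfy
\begin{equation}\label{e:W}
 \begin{aligned}
 W^+(0)&=\tau_{k-1}\,G_{k-1}(p_k)+O(\tau)\, ,& W^-(0)&=O(\tau)\, ,\\
 DW^+(0)&=\tau_{k-1}\,DG_{k-1}(p_k)+O(\tau)\, ,\quad& DW^-(0)&=O(\tau)\, .
 \end{aligned}
\end{equation}
Set $h=W^-(0)+\Lambda\tau$ and
\begin{equation}
 \omega_-=W^--W^-(0)\, ,\quad\omega_+=W^+-W^+(0)-\big(DW^+(0)-DW^-(0)\big)\cdot y\, .
\end{equation}
Both functions vanish at $0$ and have gradient $DW^-(0)$ there. So \eqref{e:Gexp} and \eqref{e:tau} give, on $\pm s\geq1$,
\begin{equation}\label{e:omega}
 |\omega_\pm|_2\leq C\,(\tau r+\Lambda\tau r^2)\, .
\end{equation}
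The $k$-th neck is the surface $X+\Phi Z$, where
\begin{equation}\label{e:Phi}
 \Phi=\zeta\phi+\chi_+\,(\xi\cdot y+\omega_+)-\chi_-\,\omega_-+(1-\zeta)\,\vartheta\, .
\end{equation}
For $s\leq-2$, it is the graph of $u_k$. For $s\geq2$, it is the graph of $\tilde U+\zeta\,(\phi^+-\vartheta)$, where
\begin{equation}
 \tilde U=h+\Lambda\tau+\tau\log r+\xi\cdot y+\omega_+\, .
\end{equation}
We have $\tilde U=U_{k-1}$, so that the upper end is the graph of $u_{k-1}$, precisely when
\begin{equation}\label{e:match}
 W^+(0)-W^-(0)=2\Lambda\tau\quad\text{and}\quad DW^+(0)-DW^-(0)=\xi\, .
\end{equation}

Define $\cE_k$ on the neck by
\begin{equation}\label{e:E}
 r^2\e^{2\sigma}H=\zeta N_k+r^2\e^{2\sigma}\big[\chi_+\,(L\tilde U+B_k^+)-\chi_-\,(LU_k-B_k^-)\big]+\cE_k\, .
\end{equation}
We claim that
\begin{equation}\label{e:Ebound}
 \|\cE_k^{\rm even}\|_0\leq C\Lambda_k\tau_k^2\quad\text{and}\quad\|\cE_k^{\rm odd}\|_0\leq C\tau_k^2\, .
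\end{equation}
By \eqref{e:phi} and \eqref{e:omega}, we have $|\Phi|_2\leq CK\Lambda\tau r$, so Lemma \ref{l:neck} applies. Using \eqref{e:Jend} and the equation for $\phi$ gives
\begin{equation}\label{e:JPhi}
 \cJ\Phi=\zeta N_k+r^2\,[\Delta_y,\zeta]\,\phi+r^2\,(\chi_+\Delta_y\omega_+-\chi_-\Delta_y\omega_-)+O(\tau^2)\, .
\end{equation}
Here the errors from $\omega_\pm$, including those where a derivative falls on $\chi_\pm$, are at most $C\,(\tau/r)^2\,|\omega_\pm|_2\leq C\tau^2$. The other errors are supported in $r\geq r_0$ and are $O(K\tau^3)$.

Now $\Delta_y\tilde U=\Delta_y\omega_+$ and $\Delta_yU_k=\Delta_y\omega_-$. Therefore, adding $(\chi_+-\chi_-)\,r^2\e^{2\sigma}qu$ to \eqref{e:JPhi} produces the explicit terms on the right of \eqref{e:E}. The only differences are the term $r^2\e^{2\sigma}q\,\zeta\vartheta=O(\tau^3)$ and terms of size $O(\Lambda\tau^3)$ supported in $|s|\leq2$. Thus \eqref{e:Ebound} follows from Lemma \ref{l:neck}.

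\medskip
\underline{The fixed point}. Define new unknowns by
\begin{align}
 \lambda_k'&=\tau_{k-1}^{-1}\,\big(W^+(0)-W^-(0)\big)\, ,\\
 \langle e_k',\cdot\rangle&=dG_{k-1}(p_k)-\tau_{k-1}^{-1}\,\big(DW^+(0)-DW^-(0)-\xi_k\big)\cdot dy\, ,\\
 N_k'&=-\zeta(r_k/2)\,\cE_k\, ,\\
 F_k'&=-(1-\zeta_k-\zeta_{k+1})\,\cR_k\, .
\end{align}
Here $e_k'$ is tangent to the unit sphere at $p_k$, and $\hat N_k'$ and $\hat F_k'$ are obtained from \eqref{e:sources} with the current $\tau_k$.

By \eqref{e:Ebound}, $\|\hat N_k'\|_0$ is at most a constant that does not depend on $K$. We take $K$ to be at least this constant. By \eqref{e:Rbound}, $\|\hat F_k'\|_{C^{0,\alpha}}=o(1)$. By \eqref{e:W}, \eqref{e:tau} and \eqref{e:phi},
\begin{equation}
 \lambda_k'=G(p_k,p_{k-1})+O(1/\Lambda_k)\quad\text{and}\quad|e_k'|\leq CK/\Lambda_k\, .
\end{equation}
Hence $\lambda_k'\in I$ and, by \eqref{e:Lambda}, $|e_k'|\leq\eta/k$ when $\epsilon$ is small. So we have a self-map of the set of unknowns.

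This map is continuous. Indeed, $p_k$, $\tau_k$, $\xi_k$ and the charts vary continuously. The functions $\phi_k$, $v_k$, and the one in \eqref{e:Gexp} vary continuously in $C^0_{\rm loc}$ and are locally bounded in $C^{2,\alpha}$, so they vary continuously in $C^2_{\rm loc}$. The Schauder--Tychonoff theorem now gives a fixed point.

At the fixed point, $\lambda_k'=\lambda_k$ is the first equation in \eqref{e:match}. Since $dG_{k-1}(p_k)=\langle e_k,\cdot\rangle$ by Definition \ref{d:robust}, the equation $e_k'=e_k$ gives the second. Thus the sheets and necks fit together to form an immersed sphere $\Sigma_n$.

By \eqref{e:v}, the bracket in \eqref{e:E} is now $\chi_+F_{k-1}-\chi_-F_k$. For $r_k\leq r_0$, this vanishes and $N_k=-\cE_k$, so $H=0$. For $r_0\leq r_k\leq5r_0$, comparing \eqref{e:R} with \eqref{e:E} shows that $\cE_k$ equals $r^2\e^{2\sigma}\cR_{k-1}$ on the upper end and $-r^2\e^{2\sigma}\cR_k$ on the lower end. Hence
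\begin{equation}
 r^2\e^{2\sigma}H=-\zeta\,\cE_k-(1-\zeta)\,\cE_k+\cE_k=0\, .
\end{equation}
Everywhere else, the right side of \eqref{e:R} is $F_k+\cR_k=0$. We conclude that the top sheet is $g$-minimal and the rest of $\Sigma_n$ is $g'$-minimal. In particular, $\Sigma_n$ is smooth.

\subsection{Embeddedness and the limit lamination}

\begin{proof}
(of Theorem \ref{t:glue}.) Divide $\Sigma_n$ into the \emph{cores} $\{|s|\leq2\}$ of the necks and the remaining \emph{sheets}, which are the graphs of the $u_k$. Let $D_k=\{r_k\leq1/\Lambda_k\}$.

Over $D_k$, the bounds \eqref{e:phi} and \eqref{e:omega} give $|\Phi|_2=o(\tau_k)$. This part of the $k$-th neck is therefore embedded: after rescaling, $\{|s|\leq3\}$ is $C^2$-close to a catenoid, the two ends are graphs, and the height is $h_k+\tau_ks+o(\tau_k)$. By \eqref{e:tau} and \eqref{e:W},
\begin{equation}\label{e:height}
 h_k=\big(\tfrac12\lambda_k+o(1)\big)\,\tau_{k-1}\, .
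\end{equation}
Off $D_k$, we have $\tau_kG_k\leq C\tau_k\log\Lambda_k=o(\tau_{k-1})$. Using this in \eqref{e:u}, together with \eqref{e:height} and the lower bound $G_{k-1}\geq c$, we get for each $k\geq1$:
\begin{itemize}
\item Sheet $k-1$ and core $k$ lie in $\{z\geq c\tau_{k-1}\}$.
\item Core $k$ and sheet $k$ lie in $\{0<z\leq C\tau_{k-1}\}$. Off $D_k$, sheet $k$ has height $o(\tau_{k-1})$.
\end{itemize}
Since $\tau_k=o(\tau_{k-1})$, it follows that sheet $k-1$ and core $k$ could meet each other, or a later piece, only within the $k$-th neck over $D_k$. We have seen that they do not, so $\Sigma_n$ is embedded. The same bounds and (W1) show that only the top sheet meets the support of $w$. Hence all of $\Sigma_n$ is $g$-minimal.

Sheet $k$ and core $k$ together have area $\Area(S)+O(\tau_k)$, and $\sum_k\tau_k\leq2\epsilon$. The piece $\{|s|\leq2\}$ of the catenoid is strictly unstable, since the Jacobi field $1-s\tanh s$ has two zeros in its interior. So each core is unstable, and (1) follows.

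The sheets are never tangent to $\partial_z$. On the catenoid, the vertical component $\tanh s$ of the normal vanishes transversally along one circle. So each core contributes exactly one closed curve, which lies over $\{r_k\leq2\tau_k\}$. With \eqref{e:height}, this gives (2) for finite $n$.

For fixed $k$, the unknowns with index $k$ lie in a compact set, and $\tau_k$ has a positive lower bound, both independent of $n$. Pass to a subsequence of $n$ so that all of them converge. The limit $\Sigma_\infty$ is given by the same formulas with infinitely many necks, and it satisfies the same bounds. It is therefore an embedded minimal plane that satisfies (2). It is complete, since a divergent path has to cross infinitely many sheets, each time traveling a distance of at least $\delta$. The convergence is smooth on compact subsets of $M\setminus S$.

Finally, let $\cS$ be the limit set of $(x_k)$. By Definition \ref{d:robust}, $\dist(p_k,x_k)\to0$ as $k\to\infty$, uniformly in $n$. If $x\in S\setminus\cS$, then there is a ball about $x$ over which all sheets with large $k$ are graphs with $C^{2,\alpha}$ norm $O(\tau_k)$, and over which there are no cores with large $k$. The remaining pieces stay a definite distance from $S$. So the curvatures are bounded near $x$, and the surfaces converge there to the lamination $\Sigma_\infty\cup S$. If $x\in\cS$, then each neighborhood of $x$ contains the $k$-th core of $\Sigma_n$, for arbitrarily large $k$ and all $n\geq k$. On this core, $|A|\geq c/\tau_k$. This gives (3).
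\end{proof}

\section{The proof of Theorem \ref{t:main}}\label{s:proof}

It remains to realize $L_\mu$ as a Jacobi operator and to check that the bump is small in $C^2$.

\begin{proof}
(of Theorem \ref{t:main}.) After scaling, which only changes $\kappa$ and $\rho$, we may assume that the round cylinder is $dz^2+g_{\Sp^2}$. Choose $J$ with $\log J>26\kappa$, and let $D$ be a disk of radius less than $\rho/2$. Let $V$ and $\delta$ be given by Proposition \ref{p:orbits}. Let $\hat g$ be equal to
\begin{equation}
 dz^2+\exp\big(\tfrac12\,\mu\,V(x)\,z^2\big)\,g_{\Sp^2}
\end{equation}
near $z=0$, and join it to $g_0$ by multiplying the exponent by a fixed cutoff function of $z$. Then $\hat g\to g_0$ smoothly as $\mu\to0$. The sphere $\{z=0\}$ is round and totally geodesic, with $\Ric(\partial_z,\partial_z)=-\mu V$. So its Jacobi operator is $L_\mu$.

Let $\hat x$ be the point $b$ for $L_\mu$. Obtain $\psi$ from $G_\mu(\cdot,\hat x)$ by cutting it off to the constant $1/\mu$ inside $B_\delta(\hat x)$. By Lemma \ref{l:limit}, both $\psi-1/\mu$ and $L_\mu\psi$ are bounded in every $C^k$, uniformly in $\mu$. We can therefore take $\varsigma(t)=\varsigma_0(\mu t)$, where $\varsigma_0\in C_0^\infty(0,\infty)$ is fixed and equals one on $[1/4,4]$. Then \eqref{e:bump} gives
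\begin{equation}
 \|w_\epsilon\|_{C^2}\leq C'\,(\mu+\epsilon+\epsilon^2/\mu)\, ,
\end{equation}
where $C'$ does not depend on $\mu$ or $\epsilon$.

Fix a small $\mu$, then $\eta$ from Proposition \ref{p:orbits}, and then a small $\epsilon$ as in Theorem \ref{t:glue}, so that $g_\epsilon$ is in the interior of the given $C^2$ neighborhood of $g_0$. Shrink $\cU$ so that it also lies in this neighborhood and so that, for $g\in\cU$, Proposition \ref{p:orbits} applies to $S_g$, the point $b$ is in $O$, and $\Area(S_g)<13$.

Apply Theorem \ref{t:glue} to the orbits in Proposition \ref{p:orbits}(1). If two words differ in one of their first $i$ letters, then their spheres $\Sigma_{2i}$ are different by Theorem \ref{t:glue}(2). We get $J^i$ embedded minimal spheres of area at most $26\,(i+1)$. Therefore, for large $a$,
\begin{equation}
 \cN(g,a)\geq J^{a/26-2}\geq\e^{\kappa a}\, .
\end{equation}
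This proves (1). For the same reason, different infinite words give different planes $\Sigma_\infty$. Together with Theorem \ref{t:glue}(3), this proves (3). Finally, applying Theorem \ref{t:glue} to the orbit in Proposition \ref{p:orbits}(2) gives (2).
\end{proof}

\appendix

\section{The Jacobi operator of the catenoid}\label{s:app}

In this appendix, we prove Lemma \ref{l:linear} by separating variables. Estimates of this kind are standard in gluing constructions; see, for instance, Mazzeo and Pacard, \cite{MP}.

\begin{proof}
(of Lemma \ref{l:linear}.) Suppose that $\|N\|_0=1$. We first solve
\begin{equation}
 (\partial_s^2+\partial_\theta^2+2\cosh^{-2}s)\,v=N\, .
\end{equation}
A Fourier coefficient of frequency $j$ must satisfy $v_j''-j^2v_j+2\,v_j\cosh^{-2}s=N_j$, where $|N_j|\leq C\cosh(s/4)$.

For $j\geq2$, this operator takes $\cosh(s/4)$ to a function that is at most $-(j^2-3)\cosh(s/4)$. By the maximum principle, there is a solution with $|v_j|\leq C\,(j^2-3)^{-1}\cosh(s/4)$. Comparing with $\cosh(s/2)$ shows that it is the only solution with this growth. These bounds are summable in $j$.

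For $j=0$, take
\begin{equation}
 v_0(s)=\int_0^s\big[(s-t)\tanh s\,\tanh t+\tanh s-\tanh t\big]\,N_0(t)\,dt\, ,
\end{equation}
which is $O(\cosh(s/4))$. For each of the two coefficients with $j=1$, take
\begin{equation}
 v_1(s)=\frac1{\cosh s}\int_0^s\cosh^2t\int_{-\infty}^t\frac{N_1(t')}{\cosh t'}\,dt'\,dt\, .
\end{equation}
This equals $\frac m2\,\chi_+\cosh s+O(\cosh(s/4))$, where $m=\int_\RR N_1/\cosh$ depends only on the odd part of $N$. Let $\tau\xi$ be the vector formed by the two numbers $m/2$.

Since $y=\tau\cosh s\ \e^{i\theta}$, we have shown that $v-\chi_+\,\xi\cdot y=O(\cosh(s/4))$. Set $\phi=v/\langle Z,\nu\rangle-\chi_+\,\xi\cdot y$. As $\langle Z,\nu\rangle=1+O(\cosh^{-2}s)$, the function $\phi$ has the same bound. By \eqref{e:Jend}, $\|\cJ\phi\|_0\leq C$, so the Schauder estimates give $\|\phi\|_2\leq C$. The continuity follows from dominated convergence for $j\leq1$, and from compactness and uniqueness for $j\geq2$.
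\end{proof}

\end{document}
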